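\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathbf A}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\SMP}{SMP}

\title{Nested definitions of optimal degree\\ in constraint languages with few subpowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bul\'in and Kompatscher proved that a constraint language with a $k$-edge polymorphism has primitive positive (pp) definitions of length $O(n^{\max(2,k-1)})$ for its $n$-ary definable relations, provided that its polymorphism algebra generates a residually finite variety. They asked whether this degree suffices in general. We show that it does if a relation, once defined, may be reused by name. No finiteness assumption on the variety is needed, and the bound is optimal up to a logarithmic factor. For $k\geq3$, the existence of such \emph{nested} definitions of length $O(n^{k-1})$ is equivalent to the existence of a $k$-edge polymorphism. The same method gives ordinary pp-definitions of polynomial length for every language with few subpowers, with a degree that depends on the language.
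\end{abstract}

\section{Introduction}

A fixed-template constraint satisfaction problem is specified by a \emph{constraint language} $\Gamma$, a finite set of relations on a finite set $A$. The relations that its instances can express are those defined by \emph{primitive positive (pp)} formulas, built from $\Gamma$ and equality by conjunction and existential quantification. We write $\langle\Gamma\rangle$ for the set of these relations. The language has \emph{few subpowers} if $\langle\Gamma\rangle$ contains only $2^{n^{O(1)}}$ relations of arity $n$. This happens exactly when $\Gamma$ has a $k$-edge polymorphism for some $k\geq 2$, and then its constraint satisfaction problem is tractable \cite{BIMMVW,IMMVW}.

Bul\'in and Kompatscher \cite{BK} conjectured that such languages have \emph{short definitions}: every $n$-ary relation in $\langle\Gamma\rangle$ should have a pp-definition of length polynomial in $n$. The Boolean case goes back to \cite{LW}. The main result of \cite{BK}, Theorem~4.6, gives length $O(n^{\max(2,k-1)})$ when the polymorphism algebra generates a residually finite variety. Section~6.4 of that paper asks whether the same degree is always enough. A residually large example with quadratic definitions appears in \cite[Example~6.1]{BK}, following \cite{Brady}. Kalampakas \cite{Kal} constructs quadratic definitions efficiently for a family of $3$-edge algebras.

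We determine the degree for \emph{nested} pp-definitions. These are sequences of pp-definitions in which each may refer to the earlier ones, and whose length is the total number of symbols. They are to pp-formulas what circuits are to Boolean formulas.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a constraint language with a $k$-edge polymorphism.
\begin{enumerate}
\item Every $n$-ary relation in $\langle\Gamma\rangle$ has a nested pp-definition of length $O(n^{\max(2,k-1)})$.
\item Every $n$-ary relation in $\langle\Gamma\rangle$ has an ordinary pp-definition of length $O(n^{c})$, where $c$ depends only on $\Gamma$.
\end{enumerate}
\end{theorem}

Part (1) is our main result. It gives the bound of \cite{BK}, with no assumption on the variety, for the number of \emph{distinct} subformulas of a pp-formula. If $k\geq 3$ is the least parameter of an edge polymorphism of $\Gamma$, then length $\Omega(n^{k-1}/\log n)$ is necessary. For $k=2$, linear equations require $\Omega(n^2/\log n)$. Part (2) is the conjecture of \cite{BK}. We do not settle the degree question for ordinary definitions, and the two parts are proved by different constructions.

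Both constructions rest on a gluing theorem for term operations. It implies that one generator can be added to an $n$-ary relation at cost $O(n)$. This already proves (1) for $k=2$. For larger $k$ a relation may need on the order of $n^{k-1}$ generators, which is too many. We therefore start from a subrelation with $O(n)$ generators and reach all other tuples by a short sequence of recursively defined moves.

We use the structure theory of Kearnes and Szendrei \cite{KS}, as \cite{BK} does. The idea of combining lexicographic forks with Higman's lemma \cite{Hig} is due to Aichinger \cite{Aic} and to Aichinger, Mayr and McKenzie \cite{AMM}. The induction in Proposition~\ref{prop:sep} resembles arguments about products of ideals of linear forms, see \cite{CH}.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} introduces nested definitions, recalls the facts we need about edge terms, and gives the lower bound. Section~\ref{sec:tools} proves the gluing theorem, and Section~\ref{sec:main} derives Theorem~\ref{thm:main}. Section~\ref{sec:smp} contains an application to subpower membership. Section~\ref{sec:disc} discusses what remains open.

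\section{Preliminaries}\label{sec:prelim}

Put $a=|A|\geq2$ and $[n]=\{1,\dots,n\}$. Let $\A=(A;\Pol(\Gamma))$ be the polymorphism algebra of $\Gamma$. The nonempty $n$-ary members of $\langle\Gamma\rangle$ are exactly the subalgebras $R\leq\A^n$ \cite{BKKR,Gei}. If the empty relation is definable, it has definitions of linear length, so we disregard it. Implicit constants may depend on $\Gamma$.

\subsection{Nested definitions}

\begin{definition}
A \emph{nested pp-definition} over $\Gamma$ is a sequence
\[
S_1(\bar x_1):=\phi_1,\quad\dots,\quad S_r(\bar x_r):=\phi_r,
\]
where $\phi_i$ is a pp-formula over $\Gamma\cup\{S_1,\dots,S_{i-1}\}$. It defines the relation $S_r$. Its \emph{length} is the total number of symbols. Each occurrence of a variable counts as one symbol, so an atom with $s$ arguments costs $\Theta(s)$.
\end{definition}

We may use any fixed finite set of relations from $\langle\Gamma\rangle$ as atoms, since this changes lengths only by a constant factor.

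A nested definition of length $s$ yields a pp-formula, not in prenex form, with $O(s)$ distinct subformulas. To see this, give each $\phi_i$ its own variables, and replace every atom $S_i(\bar z)$ by $\exists\bar x_i\,(\bar x_i=\bar z\wedge\phi_i)$. All copies of $\phi_i$ are then identical.

\subsection{Edge terms}

A \emph{$k$-edge term} is a $(k+1)$-ary term $t$ with $t(y,y,x,\dots,x)\approx t(y,x,y,x,\dots,x)\approx x$ and $t(x,\dots,x,y,x,\dots,x)\approx x$ whenever the single $y$ is in one of the positions $4,\dots,k+1$.

A \emph{fork} of $R\subseteq A^n$ is a triple $(i,r_i,r'_i)$, where $r,r'\in R$ agree on the first $i-1$ coordinates. The relation $R$ has the \emph{parallelogram property} if, for every division of its coordinates into two sets, $(x,y),(x',y),(x,y')\in R$ implies $(x',y')\in R$. This property is preserved by intersections. Hence every $R\leq\A^n$ lies in a least subalgebra $\overline R\leq \A^n$ having it.

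\begin{theorem}\label{thm:facts}
Suppose that $\A$ has a $k$-edge term.
\begin{enumerate}
\item[(a)] The variety generated by $\A$ is congruence modular \cite[Theorem~4.2]{BIMMVW}.
\item[(b)] If $R\leq R'\leq\A^n$ have the same forks and the same projections to all sets of fewer than $k$ coordinates, then $R=R'$ \cite[Corollary~3.9]{BIMMVW}; see also \cite[Lemma~4.1]{AMM}. In particular, every $R\leq\A^n$ is generated by $O(n^{k-1})$ tuples.
\item[(c)] Every $R\leq\A^n$ is the conjunction of $\overline R$ and the relations $\proj_IR$ with $|I|<k$ \cite[Theorems~3.3 and~3.6]{KS}; see also \cite[Section~4]{BK}.
\end{enumerate}
\end{theorem}

\subsection{The lower bound}

The next argument uses the independent sets of \cite{BIMMVW}.

\begin{proposition}\label{prop:lower}
If $\A$ has no $k$-edge term, where $k\geq2$, then some $n$-ary relations in $\langle\Gamma\rangle$ require nested definitions of length $\Omega(n^k/\log n)$.
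\end{proposition}

\begin{proof}
Let $\mathbf F\leq\A^{A^2}$ be the free algebra on $x,y$. For a $k$-element set $I\subseteq[n]$, let $g_I\in F^n$ equal $y$ on $I$ and $x$ elsewhere. Suppose that $g_I$ were generated by the other tuples $g_J$. Projecting to $I$, we would generate $(y,\dots,y)$ from the other tuples in $\{x,y\}^k$. This is a $k$-cube term, whose existence is equivalent to that of a $k$-edge term \cite{BIMMVW}. Thus $\A^{a^2n}$ has at least $2^{\binom nk}$ subalgebras. On the other hand, nested definitions of length at most $s$ define only $2^{O(s\log s)}$ relations.
\end{proof}

The same count applies to the $2^{\Omega(n^2)}$ subspaces of $\mathbb Z_2^n$, and gives the lower bound for $k=2$ stated in the introduction.

From now on $\A$ has a $k$-edge term.

\section{Universal-algebraic tools}\label{sec:tools}

\subsection{Interpolation by term operations}

For a finite nonempty set $V$ of variables, let $\mathbf C_V\leq\A^{A^V}$ be the algebra of term operations $A^V\to A$. We call the elements of $A^V$ \emph{points}. For a set $U$ of points, let $\theta(U)$ be the congruence of $\mathbf C_V$ consisting of the pairs that agree on $U$. Thus $\theta(U\cup U')=\theta(U)\wedge\theta(U')$.

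A partial function $f$ on $A^V$ is \emph{interpolable} on $U$ if it agrees there with a term operation. It is \emph{locally interpolable} if it is interpolable on every subset of its domain of size less than $k$.

A \emph{substitution} is a map $A^V\to A^{V'}$ of the form $v\mapsto v\circ r$, where $r\colon V'\to V$. Precomposition with a substitution takes term operations to term operations. A \emph{retraction} is an idempotent substitution $A^V\to A^V$.

\begin{lemma}\label{lem:split}
Let $\rho$ be a retraction with image $K$, and let $U_0\subseteq U$ satisfy $\rho(U_0)\subseteq U_0$. Then
\[
\theta(U)\leq\theta(U_0\cup K)\vee\theta(\rho^{-1}(U)).
\]
\end{lemma}

\begin{proof}
For $(t,t')\in\theta(U)$, the sequence $t,\ t\circ\rho,\ t'\circ\rho,\ t'$ shows that $(t,t')\in\theta(K)\vee\theta(\rho^{-1}(U))$. Both $\theta(U)$ and $\theta(\rho^{-1}(U))$ lie below $\theta(U_0)$. Now apply the modular law.
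\end{proof}

\begin{lemma}\label{lem:splice}
Let $Y\subseteq A^V$, let $f\colon Y\to A$ be locally interpolable, and let $t_0\in C_V$. Suppose that $Y_1,\dots,Y_s\subseteq Y$ and $t_1,\dots,t_s\in C_V$ satisfy:
\begin{enumerate}
\item $t_i=f$ on $Y_i$, and $(t_0,t_i)\in\theta(Y_i)\vee\theta(Y\setminus Y_i)$, for each $i\in[s]$;
\item every $y\in Y$ with $f(y)\neq t_0(y)$ lies in exactly one $Y_i$.
\end{enumerate}
Then $f$ is interpolable on $Y$.
\end{lemma}

\begin{proof}
Let $R\leq\A^Y$ consist of the restrictions of term operations to $Y$. By (1), there is a sequence of term operations from $t_0$ to $t_i$ in which consecutive members agree on $Y_i$ or on $Y\setminus Y_i$. Applying the parallelogram property along this sequence shows that $\overline R$ contains the tuple $f_i$ which equals $f$ on $Y_i$ and $t_0$ elsewhere. By (2), the tuples $f_i$ differ from $t_0|_Y$ on pairwise disjoint sets. The parallelogram property lets us make these changes simultaneously, so $f\in\overline R$. By Theorem~\ref{thm:facts}(c), $f\in R$.
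\end{proof}

\subsection{A consequence of Higman's lemma}

Suppose that $V$ is divided into \emph{parts}, and that some disjoint pairs of variables are \emph{marked}, each pair lying within one part. Let $H$ be the set of points that take equal values on at least one marked pair. For a point $s$ and a set $\mathcal X$ of parts, define $\Delta(s,\mathcal X)$ as the set of points $v$ for which there are $p,q$ in a common part outside $\mathcal X$ with
\[
v(p)=v(q)\qquad\text{and}\qquad s(p)\neq s(q).
\]

\begin{lemma}\label{lem:higman}
There is a constant $\ell$, depending only on $\A$, with the following property. Let $U_1,U_2\subseteq A^V$. Suppose that, for every $s\notin H$ and every set $\mathcal X$ of at most $\ell$ parts, $\Delta(s,\mathcal X)$ contains $U_1$ or $U_2$. Then $\theta(H)\leq\theta(U_1)\vee\theta(U_2)$.
\end{lemma}

\begin{proof}
Fix a linear order on $A$ and put $\Sigma=A\sqcup A^2$. A nonempty word $w$ over $\Sigma$ determines an ordered set of variables, with one variable for each letter from $A$ and a marked pair for each letter from $A^2$. It also determines a point $s_w$ in the obvious way. Let $B_w$ consist of the points that are lexicographically smaller than $s_w$ or take equal values on some marked pair. Put
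\[
\gamma(w)=\{(t(s_w),t'(s_w)) : (t,t')\in\theta(B_w)\}\subseteq A^2 .
\]

Write $y\preceq w$ if $y$ is obtained from $w$ by deleting letters, none of them a first occurrence. This is a well partial order \cite[Lemma~3.2]{AMM}. If $y\preceq w$, consider the substitution that fills each deleted position by copying from the first occurrence of the same letter. It maps $s_y$ to $s_w$ and preserves the lexicographic order, so it maps $B_y$ into $B_w$. Hence $\gamma(w)\subseteq\gamma(y)$. For each pair in $A^2$, the words $w$ for which $\gamma(w)$ omits that pair therefore form an upward closed set, which has finitely many minimal elements. Choose $c\geq|\Sigma|$ bounding their lengths. Then $\gamma(w)$ is determined by the \emph{profile}
\[
\pi(w)=\{y : y\preceq w,\ |y|\leq c\}.
\]

For $\xi\in\Sigma$, we have $y\preceq w\xi$ if and only if either $y=y'\xi$ with $y'\preceq w$, or $y\preceq w$ and $\xi$ occurs in $w$. The profile $\pi(w)$ determines which letters occur in $w$. So $\pi(w\xi)$ is determined by $\pi(w)$ and $\xi$, and it contains $\pi(w)$ unless $\xi$ is a new letter. Consequently, there is a constant $\ell$ such that the profile changes at most $\ell$ times as any word is read from left to right.

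Order $V$ so that the parts are intervals and the marked pairs are consecutive. Fix a point $s\notin H$, let $w$ be its word, and put $B=B_w=H\cup\{v:v<s\}$. Let $\mathcal X$ be the set of parts during which the profile changes, and put $\Delta=\Delta(s,\mathcal X)$. We claim that
\begin{equation}\label{eq:step}
\theta(B)\leq\theta(B\cup\Delta)\vee\theta(\{s\}).
\end{equation}

For every part outside $\mathcal X$ and all $p,q$ in it with $s(p)<s(q)$, append to that part a copy of the letter containing $p$, followed by a copy of the letter containing $q$. Let $p'<q'$ be the resulting copies of $p,q$. None of the appended letters changes the profile. So the new word $w'$ satisfies $\gamma(w')=\gamma(w)$. Put $s'=s_{w'}$, and let $K_{pq}$ be the set of points with equal values at $p'$ and $q'$. Let $U\subseteq B_{w'}$ consist of the points that are smaller than $s'$ or take equal values on one of the \emph{original} marked pairs.

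The retraction that copies the value at $p'$ to $q'$ has image $K_{pq}$. It maps every point $v\leq s'$ to a point strictly below $s'$. Indeed, either $v$ already differs from $s'$ before position $q'$, or $v(p')=s'(p')<s'(q')$. Thus this retraction maps $U\cup\{s'\}$ into $U$. It also preserves the other sets $K_{\tilde p\tilde q}$, since they involve different variables. Applying Lemma~\ref{lem:split} once for each pair gives
\[
\theta(B_{w'})\leq\theta(U)\leq\theta\Bigl(U\cup\bigcup K_{pq}\Bigr)\vee\theta(\{s'\}).
\]
Let $\iota$ be the substitution that gives each new variable the value of its original. It maps $s$ to $s'$, and it maps $B\cup\Delta$ into $U\cup\bigcup K_{pq}$. Given $(t_1,t_2)\in\theta(B)$, choose $(t_1',t_2')\in\theta(B_{w'})$ with $t_i'(s')=t_i(s)$. Precomposing with $\iota$ shows that $(t_1'\circ\iota,t_2'\circ\iota)$ lies in the right side of \eqref{eq:step}. Since $t_i$ and $t_i'\circ\iota$ agree at $s$, so does $(t_1,t_2)$. This proves \eqref{eq:step}.

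By modularity, \eqref{eq:step} gives $\theta(B)=\theta(B\cup\Delta)\vee\theta(B\cup\{s\})$. By hypothesis, the first joinand lies below $\theta(U_1)\vee\theta(U_2)$. Starting from $B=H$, add the points outside $H$ in increasing order. The process ends with $\theta(A^V)=0$, which proves the lemma.
\end{proof}

\subsection{A separation property}

For the rest of this section, let $V=(P\times[L])\sqcup Q$, where $P\neq\emptyset$. A point has the form $v=(v_1,\dots,v_L,z)$, with \emph{blocks} $v_j\in A^P$ and $z\in A^Q$. For a partition $\chi$ of $P$, with $|\chi|$ classes, put
\begin{align*}
D_\chi&=\{u\in A^P : u\text{ is constant on every class of }\chi\},\\
D_\chi^j&=\{v : v_j\in D_\chi\},\\
T_\chi^e&=\{v : v_j\notin D_\chi\text{ for at most $e$ indices }j\}.
\end{align*}
Let $\Omega_\chi^e$ be the union of the sets $T^e_{\chi'}$ over all partitions $\chi'$ that do not refine $\chi$. A \emph{standard retraction} onto $D_\chi^j$ chooses a representative of each class and, in block $j$, copies its value to the whole class.

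Now fix $\chi$, with classes $P_1,\dots,P_b$ and representatives $p_\sigma\in P_\sigma$. For a graph $F$ on $[b]$, viewed as a set of edges, merge $P_\sigma$ and $P_\tau$ whenever $\sigma\tau\in F$. We use the subscript $F$ for the resulting partition, writing $D_F^j$ and $T_F^e$. If $F$ is a single edge, we write $D^j_{\sigma\tau}$ and $T^e_{\sigma\tau}$. A set of points is \emph{$j$-closed} if it is preserved by replacing block $j$ with an arbitrary element of $D_\chi$.

\begin{lemma}\label{lem:forest}
If $F$ is a nonempty forest on $[b]$ and $U$ is $j$-closed, then
\[
\theta(U\cup D_F^j)\leq\bigvee_{\sigma\tau\in F}\theta(U\cup D^j_{\sigma\tau}).
\]
\end{lemma}

\begin{proof}
We use induction on the number of edges. The case of one edge is trivial. Otherwise, let $\sigma$ be a leaf with edge $\sigma\tau$, and put $F'=F\setminus\{\sigma\tau\}$. Take the standard retraction onto $D^j_{\sigma\tau}$ with representatives $p_\upsilon$, $\upsilon\neq\sigma$. It preserves $U$ and maps $D^j_{F'}$ into $D^j_F$. Lemma~\ref{lem:split} gives $\theta(U\cup D_F^j)\leq\theta(U\cup D^j_{\sigma\tau})\vee\theta(U\cup D^j_{F'})$.
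\end{proof}

\begin{proposition}\label{prop:sep}
For all $b\geq2$ and $e\geq0$ there is a number $E(b,e)$, independent of $P,Q,L$, with the following property. If $|\chi|=b$ and $Z\subseteq A^V$ is $j$-closed for every $j$, then
\[
\theta\Bigl(Z\cap\bigcup_{\sigma\neq\tau}T_{\sigma\tau}^{E(b,e)}\Bigr)\ \leq\ \theta(Z\cap T_\chi^e)\vee\theta(\Omega_\chi^e).
\]
\end{proposition}

\begin{proof}
Denote the right side by $\eta$. Put $M=\ell+3e+1$ and $E_g=(b^2+gb)M$. A \emph{marking} of a graph $G$ on $[b]$ assigns pairwise disjoint $M$-element sets $J_{\sigma\tau}\subseteq[L]$ to its edges. Given a marking, put
\[
W=\bigcup_{\sigma\tau\in G}\ \bigcup_{j\in J_{\sigma\tau}}D^j_{\sigma\tau},
\qquad
Z_G^E=Z\cap\bigcup_{\sigma\tau\notin G}T^E_{\sigma\tau}.
\]
We prove, by induction on the number $g$ of non-edges of $G$, that every marking satisfies
\begin{equation}\label{eq:marks}
\theta(W\cup Z_G^{E_g})\leq\eta .
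\end{equation}
The case $G=\emptyset$ is the proposition, with $E(b,e)=E_{\binom b2}$.

\emph{The case $g=0$.} For each marked index $j\in J_{\sigma\tau}$ in turn, apply Lemma~\ref{lem:split} to the standard retraction onto $D_\chi^j$ with representatives $p_1,\dots,p_b$. Take for $U_0$ the union of the sets belonging to the other indices. This bounds $\theta(W)$ by a join of congruences $\theta(W')$, where $W'$ is obtained from $W$ by replacing each $D^j_{\sigma\tau}$ with one of
\[
D^j_\chi\qquad\text{or}\qquad\{v:v_j(p_\sigma)=v_j(p_\tau)\}.
\]
If the first choice is made more than $e$ times, then $W'\supseteq T^e_\chi$, so $\theta(W')\leq\eta$.

Otherwise, for each edge the second choice is made at least $\ell+2e+1$ times. Mark the corresponding pairs of variables, and let $H\subseteq W'$ be the resulting set. We apply Lemma~\ref{lem:higman}, with the blocks and $Q$ as parts. Let $s\notin H$ and $|\mathcal X|\leq\ell$.

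If more than $e$ blocks outside $\mathcal X$ have $s_j\notin D_\chi$, then every $v\in T_\chi^e$ has $v_j\in D_\chi$ for one of them. Thus $T_\chi^e\subseteq\Delta(s,\mathcal X)$.

If not, then for every edge $\sigma\tau$ at least $e+1$ blocks outside $\mathcal X$ have $s_j\in D_\chi$ and $s_j(p_\sigma)\neq s_j(p_\tau)$. Let $v\in T^e_{\chi'}$, where $\chi'$ does not refine $\chi$. Some class of $\chi'$ contains elements $p\in P_\sigma$ and $q\in P_\tau$ with $\sigma\neq\tau$. In one of those $e+1$ blocks we have $v_j\in D_{\chi'}$. There $v_j(p)=v_j(q)$, while $s_j(p)\neq s_j(q)$. Thus $\Omega^e_\chi\subseteq\Delta(s,\mathcal X)$.

Lemma~\ref{lem:higman} now gives $\theta(W')\leq\theta(H)\leq\eta$.

\emph{The case $g>0$.} Let $F$ be a spanning forest of the complement of $G$. Then $D_F\subseteq D_{\sigma\tau}$ for every non-edge $\sigma\tau$ of $G$. Let $J$ be the set of marked indices, and put $U=W\cup Z_G^{E_g}$. For $j\notin J$, let $\rho_j$ be a standard retraction onto $D_F^j$. These retractions commute and preserve $U$. Applying Lemma~\ref{lem:split} to each in turn gives
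\[
\theta(U)\leq\bigvee_{S\subseteq[L]\setminus J}\theta(U_S),
\qquad
U_S=\rho_{\bar S}^{-1}(U)\cup\bigcup_{j\in S}D_F^j ,
\]
where $\rho_{\bar S}$ is the product of the $\rho_j$ with $j\notin J\cup S$. Note that $U\subseteq U_S$.

If $|S|<bM$, then $|J|+|S|\leq E_g$, so $\rho_{\bar S}(Z)\subseteq Z\cap T_F^{E_g}\subseteq U$. Hence $Z\subseteq U_S$ and $\theta(U_S)\leq\eta$.

Otherwise choose $S'\subseteq S$ of size $bM$. Let $U'$ be the least set that contains $W\cup Z_G^{E_{g-1}}$ and is $j$-closed for all $j\in S'$. Since $E_g=E_{g-1}+bM$, we have $U'\subseteq U$. Apply Lemma~\ref{lem:forest} to each $j\in S'$ in turn. This bounds $\theta(U_S)$ by a join of congruences
\[
\theta\Bigl(U'\cup\bigcup_{j\in S'}D^j_{\varepsilon_j}\Bigr),\qquad\varepsilon_j\in F .
\]
In each of them some edge $\varepsilon\in F$ occurs at least $M$ times. These occurrences extend our marking to $G\cup\{\varepsilon\}$, and $Z^{E_{g-1}}_{G\cup\{\varepsilon\}}\subseteq U'$. By induction, the congruence lies below $\eta$. This proves \eqref{eq:marks}.
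\end{proof}

\subsection{The gluing theorem}

Let $X\subseteq A^P\times A^Q$, and write $\ker u$ for the partition of $P$ into fibers of $u$. For a partition $\chi$ of $P$, put
\[
X^+=\bigcup_{(u,z)\in X}(D_{\ker u})^L\times\{z\},
\qquad
X^+_\chi=\bigcup_{\substack{(u,z)\in X\\ \ker u\text{ refines }\chi}}(D_{\ker u})^L\times\{z\}.
\]
The set $X_\chi^+$ is $j$-closed with respect to $\chi$ for every $j$. It is empty if $|\chi|>a$, and it grows as $\chi$ becomes coarser.

\begin{theorem}\label{thm:glue}
There is a number $L$, depending only on $\A$, such that the following holds for all $P,Q,X$. If $f\colon X^+\to A$ is locally interpolable, and is interpolable on every set $X_\chi^+\cap D_\chi^j$, then it is interpolable on
\[
\{(u,\dots,u,z):(u,z)\in X\}.
\]
\end{theorem}

\begin{proof}
Put $e_a=0$ and $e_{b-1}=\max(2e_b,E(b,e_b))$ for $b=a,\dots,2$. Let $L=e_1+1$.

First fix $\chi$. We show by induction on $j$ that $f$ is interpolable on $X_\chi^+\cap\bigcup_{i\leq j}D^i_\chi$. For $j>1$, put $U=X_\chi^+\cap\bigcup_{i<j}D_\chi^i$ and $U'=X_\chi^+\cap D_\chi^j$. A standard retraction onto $D^j_\chi$ maps $U$ into $U\cap U'$. So Lemma~\ref{lem:split}, with $U_0=\emptyset$, gives $\theta(U\cap U')\leq\theta(U')\vee\theta(U)$. Lemma~\ref{lem:splice}, with the single set $Y_1=U'$, now combines the interpolants on $U$ and $U'$.

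Thus there is a term operation $t_\chi$ that agrees with $f$ on $Y_\chi^e:=X_\chi^+\cap T_\chi^e$ for all $e<L$. We show by induction on $b$ that $f$ is interpolable on
\[
Y^{(b)}=\bigcup_{|\chi|\leq b}Y_\chi^{e_b}.
\]
This suffices, because $(u,\dots,u,z)\in Y^0_{\ker u}\subseteq Y^{(a)}$ for $(u,z)\in X$.

For $b=1$ there is only one partition. Let $b\geq2$, write $e=e_b$, and let $t_0$ agree with $f$ on $Y^{(b-1)}$. Suppose that $|\chi|=b$. Each set $X_\chi^+\cap T_{\sigma\tau}^{e_{b-1}}$ lies in both $Y^{(b-1)}$ and $Y_\chi^{e_{b-1}}$, so $t_0$ and $t_\chi$ agree on it. Proposition~\ref{prop:sep} gives
\[
(t_0,t_\chi)\in\theta(Y_\chi^e)\vee\theta(\Omega_\chi^e)\leq\theta(Y^e_\chi)\vee\theta(Y^{(b)}\setminus Y_\chi^e).
\]
The last inequality holds because no other partition with at most $b$ classes refines $\chi$.

Finally, let $\chi,\chi'$ be distinct partitions with $b$ classes, and let $\psi$ be their finest common coarsening. Then $|\psi|<b$ and $D_\chi\cap D_{\chi'}=D_\psi$. Therefore $Y_\chi^e\cap Y_{\chi'}^e\subseteq Y_\psi^{2e}\subseteq Y^{(b-1)}$. It follows that every point of $Y^{(b)}$ where $f\neq t_0$ lies in exactly one $Y_\chi^e$ with $|\chi|=b$. Lemma~\ref{lem:splice} completes the induction.
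\end{proof}

\section{Main result}\label{sec:main}

\subsection{Definitions from generators}

Fix $L$ as in Theorem~\ref{thm:glue}. Given a partition $P=B_1\sqcup\dots\sqcup B_L$, define the substitution
\[
\mu(v_1,\dots,v_L,z)=(u,z),\qquad\text{where }u|_{B_j}=v_j|_{B_j}\text{ for all }j .
\]
Note that $\mu(u,\dots,u,z)=(u,z)$. We apply the gluing theorem to functions $f\circ\mu$, first with sets $B_j$ of bounded size and then with large ones.

\begin{lemma}\label{lem:diag}
There is a number $N>a$, depending only on $\A$, with the following property. For every finite set $Q$ and every $X_0\subseteq A^Q$, a function $f\colon A^N\times X_0\to A$ is interpolable if and only if it is interpolable on every set
\[
\{u\in A^N:u(p)=u(q)\}\times X_0,\qquad 1\leq p<q\leq N .
\]
\end{lemma}

\begin{proof}
Take $N=\max(L(a+1),a^{k-1}+1)$, and divide $P=[N]$ into sets $B_j$ with more than $a$ elements each. Put $X=A^N\times X_0$, and suppose that $f$ is interpolable on the displayed sets.

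Since $N>a^{k-1}$, any $k-1$ points of $X$ lie in one of these sets. Hence $f\circ\mu$ is locally interpolable on $X^+$. If $|\chi|\leq a$, then $B_j$ contains two elements $p,q$ of the same class. So $\mu$ maps $X_\chi^+\cap D^j_\chi$ into the corresponding displayed set. Theorem~\ref{thm:glue} applies to $f\circ\mu$. Identifying the $L$ blocks of the resulting term operation gives an interpolant of $f$. The converse is trivial.
\end{proof}

\begin{theorem}\label{thm:gens}
Every $R\leq\A^n$ generated by $m\geq1$ tuples has a nested pp-definition of length $O(nm)$. It can be computed from the generators in polynomial time, and consists of $O(m)$ formulas of length $O(n)$.
\end{theorem}

\begin{proof}
Let $g_1,\dots,g_m$ be the generators. For $s\in\{N-1,N\}$ and $0\leq j\leq m$, let $R_j^s$ be the relation with coordinate set $A^s\times[n]$ consisting of the tuples
\[
\bigl(t(u,g_1(i),\dots,g_j(i))\bigr)_{u\in A^s,\ i\in[n]},
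\]
where $t$ ranges over the $(s+j)$-ary term operations. Each of these relations has arity $O(n)$. They can be defined successively as follows.
\begin{enumerate}
\item The relation $R_0^{N-1}$ is defined by one atom for the fixed relation $\mathbf C_{[N-1]}$, together with $O(n)$ equalities.
\item The relation $R_j^N$ is the conjunction of $\binom N2$ copies of $R_j^{N-1}$, one for each set $\{u:u(p)=u(q)\}$, identified with $A^{N-1}$. This is Lemma~\ref{lem:diag}, with $X_0$ the set of columns $(g_1(i),\dots,g_j(i))$. Repeated columns cause no difficulty: every $u\in A^N$ lies in one of these sets, so the conjunction forces equal values at equal points.
\item The relation $R_{j+1}^{N-1}$ is the projection of $R_j^N$ to the coordinates $((u,g_{j+1}(i)),i)$, for $u\in A^{N-1}$ and $i\in[n]$.
\item The relation $R$ is the projection of $R_m^{N-1}$ to the coordinates $((g_1(i),\dots,g_1(i)),i)$, for $i\in[n]$.
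\end{enumerate}
Each formula is explicit and has length $O(n)$.
\end{proof}

\begin{theorem}\label{thm:flat}
There is a constant $c$, depending only on $\A$, such that every $R\leq\A^n$ generated by $m\geq1$ tuples has an ordinary pp-definition of length $O(n^{k-1}m^c)$.
\end{theorem}

\begin{proof}
For nonempty $X\subseteq A^m$, let $R_X\leq\A^X$ be the relation of all interpolable functions on $X$. Up to repeated coordinates, $R$ has this form, with $X$ the set of columns of the generators. We prove by induction on $m$ that $R_X$ has a definition of length at most $C|X|^{k-1}m^c$. For $m<2L(a+1)$ there are only finitely many such relations.

For larger $m$, take $P=[m]$ and $Q=\emptyset$, and divide $P$ into sets $B_j$ of size at least $\lfloor m/L\rfloor$. Put
\[
X'=\mu(X^+),\qquad X_{j,\chi}=\mu(X^+_\chi\cap D^j_\chi).
\]
Use one variable for each point of $X'$. Impose $R_U$ for every nonempty $U\subseteq X'$ with $|U|<k$, and impose $R_{X_{j,\chi}}$ whenever $X_{j,\chi}\neq\emptyset$. Quantify the variables outside $X$. Every term operation satisfies these constraints. Conversely, if $f$ satisfies them, then Theorem~\ref{thm:glue} applied to $f\circ\mu$ shows that $f|_X\in R_X$. So the formula defines $R_X$.

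We have $|X'|\leq a^{aL}|X|$. Each $\ker u$ has at most $a^a$ coarsenings, so $\sum_{j,\chi}|X_{j,\chi}|\leq c_1|X|$ with $c_1=La^{a(L+1)}$. The points of $X_{j,\chi}$ are constant on the at most $a$ sets into which $\chi$ divides $B_j$. Identifying variables accordingly, we may regard $X_{j,\chi}$ as a subset of $A^{m'}$ with
\[
m'\leq m-\lfloor m/L\rfloor+a\leq\bigl(1-\tfrac1{2L}\bigr)m .
\]
After inserting the inductive definitions, the length is at most
\[
c_2|X|^{k-1}+C\,c_1^{k-1}\bigl(1-\tfrac1{2L}\bigr)^c\,|X|^{k-1}m^c
\]
for a constant $c_2$. Choose $c$ with $c_1^{k-1}(1-\frac1{2L})^c\leq\frac12$. Then choose $C\geq2c_2$ large enough for the base cases.
\end{proof}

\subsection{The optimal degree}

Together with Theorem~\ref{thm:facts}(b), Theorem~\ref{thm:gens} gives nested definitions of length $O(n^k)$. To save a factor of $n$ when $k\geq3$, we need two lemmas. The first bounds distances in a compatible graph.

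\begin{lemma}\label{lem:diam}
Let $R\leq\A^n$, and let $\varrho\leq R^2$ be reflexive. Then the transitive closure of $\varrho$ equals the relational power $\varrho^s$ for some $s=O(n^{\max(1,k-2)})$.
\end{lemma}

\begin{proof}
Let $r_0,\dots,r_s$ be a shortest $\varrho$-path between its endpoints. Then $(r_0,r_j)\in\varrho^j\setminus\varrho^{j-1}$ for $j\in[s]$, where $\varrho^0$ is equality on $R$. The relations $\varrho^j\leq\A^{2n}$ increase. Hence, for all but at most $2na^2$ indices $j$, the relations $\varrho^{j-1}$ and $\varrho^j$ have the same forks.

Fix such a $j$. The tuples of $\varrho^j$ whose projections to fewer than $k$ coordinates all occur in $\varrho^{j-1}$ form a subalgebra. By Theorem~\ref{thm:facts}(b), this subalgebra is $\varrho^{j-1}$. So there is a set $I_j$ of fewer than $k$ coordinates with
\[
\proj_{I_j}(r_0,r_j)\notin\proj_{I_j}\varrho^{j-1}.
\]
Since $(r_j,r_j)\in\varrho^{j-1}$, the set $I_j$ meets the first $n$ coordinates. Its part $J_j$ in the last $n$ coordinates therefore has at most $k-2$ elements.

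Suppose that two such indices $j<j'$ had $J_j=J_{j'}$, and that $r_j,r_{j'}$ agreed on this set. Then $(r_0,r_j)\in\varrho^{j'-1}$ would agree with $(r_0,r_{j'})$ on $I_{j'}$, a contradiction. There are only $O(n^{k-2})$ possibilities for $J_j$ and the values of $r_j$ on it. Hence $s=O(n+n^{k-2})$.
\end{proof}

For $R\leq\A^n$, let $\epsilon_i$ be the kernel of the $i$th projection of $R$. For a congruence $\eta$ of $R$, put
\[
I_\eta=\{i:\epsilon_i\leq\eta\},\qquad\beta_\eta=\bigwedge_{i\notin I_\eta}\epsilon_i .
\]
Thus $\beta_\eta$ relates the tuples that differ only within $I_\eta$.

\begin{lemma}\label{lem:few}
Let $\kappa$ be a congruence of $R\leq\A^n$. Let $\mathcal E$ be the set of congruences $\eta$ with $I_\eta\neq\emptyset$ and $\kappa\not\leq\eta$, and put $\beta=\bigvee_{\eta\in\mathcal E}\beta_\eta$. Then some subalgebra $S\leq R$ generated by at most $|R/\kappa|+2an$ tuples meets every $\beta$-class.
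\end{lemma}

\begin{proof}
Consider the kernels of the projections to initial segments of $[n]$. By modularity, the interval between consecutive kernels is isomorphic to an interval above some $\epsilon_i$. Hence the congruence lattice of $R$ has length at most $an$. Fix a maximal chain from $\beta$ to $\beta\vee\kappa$.

We first show that each cover $\alpha\prec\alpha'$ in this chain is abelian. We use that the modular commutator is monotone, distributes over joins, and lies below the meet \cite{FM}. Suppose that $[\alpha',\alpha']\not\leq\alpha$. Choose $\eta\geq\alpha$ maximal subject to $\alpha'\not\leq\eta$, so that $\alpha'\wedge\eta=\alpha$. If $\gamma,\delta\not\leq\eta$, then
\[
[\alpha',\alpha']\leq[\gamma\vee\eta,\delta\vee\eta]\leq(\gamma\wedge\delta)\vee\eta ,
\]
which forces $\gamma\wedge\delta\not\leq\eta$. Thus $\eta$ is meet-prime. Since $\bigwedge_i\epsilon_i=0$, we get $I_\eta\neq\emptyset$. Also $\beta\leq\eta$ and $\alpha'\not\leq\eta$, so $\kappa\not\leq\eta$. Therefore $\eta\in\mathcal E$, and $\beta_\eta\leq\beta\leq\eta$. By meet-primeness and the definition of $\beta_\eta$, this is impossible.

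Let $S$ be generated by one member of each $\kappa$-class and, for each cover $\alpha\prec\alpha'$ in the chain, by the two members of a pair in $\alpha'\setminus\alpha$. Then $S$ meets every $(\beta\vee\kappa)$-class. We show that if $S$ meets every $\alpha'$-class, then it meets every $\alpha$-class.

Work in $R/\alpha$, and let $S'$ be the image of $S$. The abelian congruence $\nu=\alpha'/\alpha$ is generated by a pair $x,y\in S'$. A difference term $d$ satisfies the Mal'tsev identities on each $\nu$-class, and commutes with term operations on $\nu$-related triples \cite[Theorem~5.5 and Proposition~5.7]{FM}. Given a term $t$ and parameters $\bar c$, choose $\bar c'$ in $S'$ coordinatewise $\nu$-related to $\bar c$. Then
\[
t(y,\bar c)=d\bigl(t(y,\bar c'),\,t(x,\bar c'),\,t(x,\bar c)\bigr).
\]
So $t(x,\bar c)\in S'$ implies $t(y,\bar c)\in S'$, and the converse holds by symmetry. These pairs generate $\nu$ as an equivalence relation. Hence $S'$ is a union of $\nu$-classes, and $S'=R/\alpha$.
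\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) follows from Theorems~\ref{thm:flat} and~\ref{thm:facts}(b). For part (1), put $k^*=\max(2,k-1)$.

Say that $R\leq\A^n$ has \emph{type $(h,c)$} if it has congruences $\kappa_i\geq\epsilon_i$, for $i\in[n]$, such that
\begin{itemize}
\item there are at most $c$ distinct congruences among the $\kappa_i$, and
\item each $\kappa_i/\epsilon_i$, as a congruence of $\proj_iR$, contains at most $h$ pairs of distinct elements.
\end{itemize}
Every relation has type $(a^2,1)$, by taking all $\kappa_i$ to be the full congruence. We prove by induction on $h$, for all $c$, that relations of type $(h,c)$ have nested definitions of length $O(n^{k^*})$. The constant may depend on $h$ and $c$.

\emph{Reduction to the parallelogram property.} The relation $\overline R$ has the same unary projections as $R$, because their product has the parallelogram property. If $\kappa_i=\kappa_j$, then $R$ satisfies a binary constraint saying that the classes of its $i$th and $j$th entries correspond under a fixed isomorphism of quotients. This constraint is invariant and has the parallelogram property, so $\overline R$ satisfies it too. Thus $\overline R$ also has type $(h,c)$. By Theorem~\ref{thm:facts}(c), we can recover $R$ from $\overline R$ at cost $O(n^{k-1})$. So assume that $R=\overline R$.

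\emph{The starting relation.} Put $\kappa=\bigwedge_i\kappa_i$, so that $|R/\kappa|\leq a^c$. Take $\mathcal E$, $\beta$ and $S$ from Lemma~\ref{lem:few}. By Theorem~\ref{thm:gens}, $S$ has a nested definition of length $O(n^2)$. If $h=0$, then $\kappa\leq\epsilon_i$ for all $i$. In that case $\mathcal E=\emptyset$ and $S=R$, and we are done.

\emph{The moves.} Let $h>0$. At most $a^a$ congruences lie above any given $\epsilon_i$, so
\begin{equation}\label{eq:sum}
\sum_{\eta\in\mathcal E}|I_\eta|\leq a^an .
\end{equation}
For $\eta\in\mathcal E$, define the $2|I_\eta|$-ary invariant relation
\[
\Lambda_\eta=\{(\proj_{I_\eta}r,\ \proj_{I_\eta}r'):(r,r')\in\beta_\eta\}.
\]
For $i\in I_\eta$ we have $\epsilon_i\leq\kappa_i\wedge\eta<\kappa_i$, since $\kappa\not\leq\eta$. On both copies of coordinate $i$, use the congruence of $\proj_iR$ induced by $\kappa_i\wedge\eta$. The preimages of these congruences in $\Lambda_\eta$ take at most $c$ values on each of the two halves. So $\Lambda_\eta$ has type $(h-1,2c)$. By induction and \eqref{eq:sum}, all the relations $\Lambda_\eta$ together have nested definitions of length $O(n^{k^*})$.

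An \emph{$\eta$-move} from a tuple $r$ replaces its entries on $I_\eta$ by a tuple $z$ with $(\proj_{I_\eta}r,z)\in\Lambda_\eta$, and leaves the other entries unchanged. By the parallelogram property, the results of $\eta$-moves from $r\in R$ lie in $R$. They are therefore exactly the members of the $\beta_\eta$-class of $r$.

\emph{The final formula.} Let $\varrho$ be the composition of all $\beta_\eta$, $\eta\in\mathcal E$, in a fixed order; if $\mathcal E=\emptyset$, let it be equality. Its transitive closure is $\beta$. By Lemma~\ref{lem:diam}, $\beta=\varrho^s$ for some $s=O(n^{k^*-1})$. Since $S$ meets every $\beta$-class, $R$ consists exactly of the tuples obtained from a member of $S$ by $s$ rounds, each making one $\eta$-move for every $\eta\in\mathcal E$ in the fixed order.

This description is a pp-formula in $S$ and the $\Lambda_\eta$. Each $\eta$-move needs one atom and $|I_\eta|$ new variables. By \eqref{eq:sum}, one round has length $O(n)$. The formula thus has length $O(ns+n)=O(n^{k^*})$, which completes the induction.
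\end{proof}

Combining Theorem~\ref{thm:main} with Proposition~\ref{prop:lower} gives the following characterization.

\begin{corollary}
Let $\Gamma$ be any constraint language and let $k\geq3$. Then $\Gamma$ has a $k$-edge polymorphism if and only if its $n$-ary definable relations have nested pp-definitions of length $O(n^{k-1})$.
\end{corollary}

\section{The subpower membership problem}\label{sec:smp}

The problem $\SMP(\A)$ asks whether a tuple $g\in A^n$ lies in the subalgebra generated by given tuples $g_1,\dots,g_m$. It was asked in \cite{IMMVW} whether this is tractable for all algebras with few subpowers, and \cite{BMS} settled the residually finite case. Bul\'in and Kompatscher observed that efficiently computable short definitions would suffice. Nested definitions serve equally well.

\begin{corollary}
If $\A$ is a finite algebra with an edge term, then $\SMP(\A)$ is in $\mathrm P$.
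\end{corollary}

\begin{proof}
The proof of Theorem~\ref{thm:gens} applies to any such algebra. We use compact representations with respect to its edge operation, which have size polynomial in the arity. Products, equality constraints, singleton constraints and projections can be performed on them in polynomial time \cite[Section~4]{IMMVW}; an explicit account is in \cite{Kal}. Each of the $O(m)$ formulas in Theorem~\ref{thm:gens} is a projection of a product of boundedly many relations of arity $O(n)$, subject to $O(n)$ equalities. So we can compute compact representations of the successive relations in polynomial time. Finally, test membership of $g$ by imposing $n$ singleton constraints.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} determines the degree for nested definitions, but not for ordinary ones. Expanding the definition in Theorem~\ref{thm:gens} can produce an exponentially long formula. The exponent in Theorem~\ref{thm:flat} depends on the constant $\ell$ of Lemma~\ref{lem:higman}, for which our proof gives no bound. In the residually finite case, \cite{BK} therefore still gives the better bound for ordinary definitions.

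\begin{question}
Is there a bound on the degree of ordinary pp-definitions that depends only on $k$?
\end{question}

We do not know the answer even for the four-element Mal'tsev algebras $(\mathbb Z_4;+,2x_1\cdots x_r)$ as $r$ varies. Since all of them have nested definitions of quadratic length, a superquadratic lower bound for any one of them would separate ordinary definitions from nested ones.

\begin{thebibliography}{99}

\bibitem{Aic} E.~Aichinger, \emph{Constantive Mal'cev clones on finite sets are finitely related}, Proc. Amer. Math. Soc. 138 (2010), 3501--3507.

\bibitem{AMM} E.~Aichinger, P.~Mayr, and R.~McKenzie, \emph{On the number of finite algebraic structures}, J. Eur. Math. Soc. 16 (2014), 1673--1686.

\bibitem{BIMMVW} J.~Berman, P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard, \emph{Varieties with few subalgebras of powers}, Trans. Amer. Math. Soc. 362 (2010), 1445--1473.

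\bibitem{BKKR} V.~G.~Bodnar\v{c}uk, L.~A.~Kalu\v{z}nin, V.~N.~Kotov, and B.~A.~Romov, \emph{Galois theory for Post algebras I, II}, Cybernetics 5 (1969), 243--252 and 531--539.

\bibitem{Brady} Z.~Brady, \emph{Notes on CSPs and polymorphisms}, arXiv:2210.07383.

\bibitem{BMS} A.~Bulatov, P.~Mayr, and \'A.~Szendrei, \emph{The subpower membership problem for finite algebras with cube terms}, Log. Methods Comput. Sci. 15(1) (2019), 11:1--11:48.

\bibitem{BK} J.~Bul\'in and M.~Kompatscher, \emph{Polynomial definability in constraint languages with few subpowers}, arXiv:2305.01984. Preliminary version in MFCS 2023.

\bibitem{CH} A.~Conca and J.~Herzog, \emph{Castelnuovo--Mumford regularity of products of ideals}, Collect. Math. 54 (2003), 137--152.

\bibitem{FM} R.~Freese and R.~McKenzie, \emph{Commutator Theory for Congruence Modular Varieties}, Cambridge University Press, 1987.

\bibitem{Gei} D.~Geiger, \emph{Closed systems of functions and predicates}, Pacific J. Math. 27 (1968), 95--100.

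\bibitem{Hig} G.~Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) 2 (1952), 326--336.

\bibitem{IMMVW} P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard, \emph{Tractability and learnability arising from algebras with few subpowers}, SIAM J. Comput. 39 (2010), 3023--3037.

\bibitem{Kal} A.~Kalampakas, \emph{Automatic constraints with few subpowers and graphoid recognition}, arXiv:2609.07891.

\bibitem{KS} K.~A.~Kearnes and \'A.~Szendrei, \emph{Clones of algebras with parallelogram terms}, Internat. J. Algebra Comput. 22 (2012), 1250005.

\bibitem{LW} V.~Lagerkvist and M.~Wahlstr\"om, \emph{Polynomially closed co-clones}, Proceedings of ISMVL 2014, 85--90.

\end{thebibliography}

\end{document}
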